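\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

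\title[Harmonic maps on noncommutative tori]{Harmonic maps and their heat flow on noncommutative tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an Eells--Sampson theorem for the noncommutative harmonic maps of D\k{a}browski, Krajewski and Landi and of Mathai and Rosenberg. It holds on every irrational rotation algebra and on almost every noncommutative $3$-torus, although its commutative counterpart is false.

In detail, the harmonic map heat flow of any smooth unitary or projection in $M_n(A_\theta)$ exists for all time and converges smoothly. For $2\times2$ matrices over a $2$-torus this property characterises the irrationality of $\theta$. Weak harmonic unitaries are smooth, the critical energies form a discrete set, and every nontrivial homotopy class of projections contains harmonic projections of arbitrarily large energy. For an arbitrary finitely generated target C$^*$-algebra, the energy has a weak minimiser in each $K$-theory class in which it is not identically infinite.
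\end{abstract}

\maketitle

\section{Introduction}

In~\cite{DKL}, D\k{a}browski, Krajewski and Landi introduced harmonic maps into noncommutative geometry. A map from the noncommutative torus to a target with C$^*$-algebra $B$ is a $*$-homomorphism $\varphi\colon B\to A_\theta$. Once generators $b_1,\dots,b_r$ of $B$ are fixed, its energy is
\begin{equation}\label{Eqn=Energy}
E(\varphi)=\frac12\sum_{i,j}\tau\big(\partial_j\varphi(b_i)^*\,\partial_j\varphi(b_i)\big),
\end{equation}
where $\tau$ is the trace and the $\partial_j$ are the canonical derivations. Critical points of $E$ are called \emph{harmonic}. The basic targets are $B=\C^2$ and $B=C(\T)$, for which a map is a projection or a unitary. They give the noncommutative Grassmannian and principal chiral models. Rosenberg~\cite{Ros} took harmonic unitaries as a test case for a theory of nonlinear elliptic equations on $A_\theta$, and Mathai and Rosenberg~\cite{MR} treated targets that are themselves noncommutative tori.

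The harmonic maps found in this line of work are explicit. Self-dual projections were built from Gaussians in~\cite{DKL}, and through Gabor frames in~\cite{DLL,DJLL}. Li proved in the appendix to~\cite{MR} that monomials minimise the energy in their components of the unitary group of $A_\theta$, as conjectured in~\cite{Ros}. See~\cite{Lee} for further examples. Semilinear heat equations on $A_\theta$ were recently studied in~\cite{YY}. To our knowledge, however, the general existence problem has remained open: can a given map be deformed to a harmonic one by the heat flow, as in the theorem of Eells and Sampson~\cite{ES}, and does the energy attain its infimum in a given topological class?

The commutative theory suggests a negative answer. The theorem of~\cite{ES} requires a target of nonpositive curvature, which Grassmannians and unitary groups are not. On surfaces the flow can blow up in finite time~\cite{CDY}, and there is no harmonic map $\T^2\to S^2$ of degree one~\cite{EW}. In dimension three, blow-up occurs at arbitrarily small energy~\cite{CD}, and weak solutions can be everywhere discontinuous~\cite{Riv}. We show that all of these phenomena disappear under an arithmetic condition on $\theta$.

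\vspace{0.3cm}

\noindent{\bf The heat flow.} Let $d\in\{2,3\}$ and let $\theta$ be a real skew-symmetric $d\times d$ matrix. For $d=2$ we identify $\theta$ with the number $\theta_{12}$. Put
\[
N_\theta(R)=\#\big\{k\in\Z^d : |k|_\infty\le R,\ \dist_\infty(\theta k,\Z^d)\le 1/R\big\},
\qquad
\eta_j=\big(2^{j(d-4)}N_\theta(2^j)\big)^{1/4}.
\]
We call $\theta$ \emph{subcritical} if $\eta_j\to0$. For $d=2$ this means exactly that $\theta$ is irrational, and for $d=3$ it holds for almost every $\theta$ (Proposition~\ref{Prop=Arithmetic}).

Fix $n\ge1$. Let $A=M_n(A_\theta)$, let $\cA\subseteq A$ be the Fr\'echet algebra of smooth elements, and let $\cM\supseteq A$ be the von Neumann algebra associated with $\tau$. A unitary $u\in\cA$ has energy $E(u)=\frac12\sum_j\|\partial_ju\|_2^2$. It is harmonic if its \emph{tension}
\[
\cT(u)=u\sum_{j=1}^d\partial_j(u^*\partial_ju)
\]
vanishes. We treat projections $p$ as self-adjoint unitaries $u=1-2p$. The equation $\cT(u)=0$ then becomes the equation $[p,\Delta p]=0$ of~\cite{DKL}.

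\begin{theoremx}\label{Thm=A}
Let $\theta$ be subcritical and let $u_0\in\cA$ be unitary. There is a unique smooth path of unitaries $u\colon[0,\infty)\to\cA$ with
\begin{equation}\label{Eqn=Flow}
\partial_tu=\cT(u),\qquad u(0)=u_0,
\end{equation}
and $u(t)$ converges in $\cA$ to a harmonic unitary as $t\to\infty$. If $u_0$ is self-adjoint, then so are all $u(t)$ and the limit.
\end{theoremx}

There is no smallness assumption on $u_0$, and for $d=2$ there is no Diophantine assumption on $\theta$. For $d=n=2$ the hypothesis is also necessary (Proposition~\ref{Prop=Sharp}).

\vspace{0.3cm}

\noindent{\bf Proof methods.} The Sobolev and Nikolskii inequalities for quantum tori in~\cite{XXY,RST} hold for all $\theta$ with the commutative exponents. At those exponents our problem is critical for $d=2$ and supercritical for $d=3$. We therefore need an inequality that is sensitive to $\theta$. A trigonometric polynomial $x$ of degree $2^j$ satisfies
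\begin{equation}\label{Eqn=IntroBernstein}
\|x\|\lesssim\eta_j\,2^j\,\|x\|_2 .
\end{equation}
We obtain this by passing to $A_\theta\otimes A_\theta$ and applying Weyl differencing, followed by a box counting argument familiar from the circle method~\cite{Dav}. The idea that noncommutativity prevents instantons from shrinking comes from physics~\cite{NS}. On the Moyal plane one even has $L^2\subseteq L^\infty$, which McDonald~\cite{McD} applied to nonlinear equations. On tori that inclusion fails, and~\eqref{Eqn=IntroBernstein} is a weaker substitute.

For subcritical $\theta$, the bound~\eqref{Eqn=IntroBernstein} gives Ladyzhenskaya's inequality with an arbitrarily small leading constant. We insert this in the scheme of Struwe~\cite{Str}, where it takes the place of the smallness of the energy on small discs. In particular, we never have to localise. Convergence then follows by the method of Simon~\cite{Sim}.

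\vspace{0.3cm}

\noindent{\bf Harmonic maps in a given class.} Our second result describes the critical points. A unitary $u\in\cM$ is \emph{weakly harmonic} if it lies in the Sobolev space $H^1$ and $\sum_j\partial_j(u^*\partial_ju)=0$ as a Fourier series.

\begin{theoremx}\label{Thm=B}
Let $\theta$ be subcritical.
\begin{enumerate}[\rm(1)]
\item Every weakly harmonic unitary belongs to $\cA$.
\item For each $\Lambda>0$, the harmonic unitaries of energy at most $\Lambda$ form a compact subset of $\cA$, on which $E$ takes finitely many values.
\item Let $\cC$ be a connected component of the unitary group of $A$, or of the set of self-adjoint unitaries in $A$ other than $\pm1$. Then $E$ attains its minimum on $\cC\cap\cA$, and $\cC$ contains harmonic elements of arbitrarily large energy.
\end{enumerate}
\end{theoremx}

Self-dual and anti-self-dual projections minimise the energy in their components~\cite{DKL}. So every nontrivial homotopy class of projections in an irrational rotation algebra contains infinitely many harmonic projections of neither type. For $d=3$, part (3) should be compared with maps $\T^3\to SU(2)$ of degree one, whose energy can be made arbitrarily small by rescaling. Part (1) follows the conservation law approach of H\'elein~\cite{Hel}, and for $d=2$ we prove it for every $\theta$.

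Finally, we allow an arbitrary target. Let $B$ be a unital C$^*$-algebra generated by $b_1,\dots,b_r$. A \emph{finite energy map} is a unital $*$-homomorphism $\varphi\colon B\to\cM$ with $\varphi(b_i)\in H^1$ for all $i$. In Section~\ref{Sect=Targets} we attach to it a homomorphism $K_*(\varphi)\colon K_*(B)\to K_*(A)$, which is the usual one if $\varphi(B)\subseteq A$.

\begin{theoremx}\label{Thm=C}
Let $\theta$ be subcritical and let $\varphi_0$ be a finite energy map. Then the energy~\eqref{Eqn=Energy} attains its infimum on the set of finite energy maps $\varphi$ with $K_*(\varphi)=K_*(\varphi_0)$. If $\sum_j\eta_j<\infty$, then every finite energy map takes values in $A$.
\end{theoremx}

The last condition holds for $d=2$ if $\theta$ is irrational and not a Liouville number, and for $d=3$ almost everywhere. The minimisers are smooth for $B=C(\T)$ and $B=\C^2$. We do not prove smoothness for other targets; see Remark~\ref{Rmk=Limits}.

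\vspace{0.3cm}

\noindent{\bf Structure of the paper.} Section~\ref{Sect=Prelim} fixes notation and states two theorems that we quote. The inequality~\eqref{Eqn=IntroBernstein} is proved in Section~\ref{Sect=Bernstein}. Section~\ref{Sect=Estimates} gives the estimates for the flow. Theorems~\ref{Thm=A}, \ref{Thm=B} and~\ref{Thm=C} are proved in Sections~\ref{Sect=ProofA}, \ref{Sect=ProofB} and~\ref{Sect=Targets}, respectively.

\section{Preliminaries}\label{Sect=Prelim}

General references are~\cite{Con,Rie88} for noncommutative tori and~\cite{XXY} for their function spaces.

\subsection{General notation} Throughout, $d\in\{2,3\}$. The notation $X\lesssim Y$ means $X\le CY$, where $C$ may depend on $d$, $n$, $\theta$ and the Sobolev exponents involved. Other dependencies are shown by subscripts. We write $|\cdot|$ and $|\cdot|_\infty$ for the Euclidean and maximum norms on $\R^d$, and $\langle m\rangle=(1+|m|^2)^{1/2}$.

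\subsection{Noncommutative tori} The algebra $A_\theta$ is the universal C$^*$-algebra generated by unitaries $U^m$, $m\in\Z^d$, with
\[
U^mU^k=e^{\pi i\, m\cdot\theta k}\,U^{m+k}.
\]
Thus $(U^m)^*=U^{-m}$. Its canonical faithful tracial state vanishes on $U^m$ for $m\neq0$. We tensor it with the normalised trace of $M_n$ to get $\tau$, and we let $\cM$ be the weak closure of $A$ in the associated representation. The operator norm is $\|\cdot\|$, and the norm of $L^p=L^p(\cM,\tau)$ is $\|\cdot\|_p$.

Each $x\in L^1$ has a Fourier series $\sum_m\hat x(m)\otimes U^m$ with $\hat x(m)\in M_n$. Its partial sum over $|m|_\infty\le R$ is denoted by $S_Rx$. Put $P_0=S_1$ and $P_j=S_{2^j}-S_{2^{j-1}}$ for $j\ge1$. The formulas
\[
\alpha_h(U^m)=e^{i m\cdot h}U^m\quad(h\in\R^d),\qquad \partial_jU^m=im_jU^m
\]
define trace preserving automorphisms and $*$-derivations. Let $\Delta=\sum_j\partial_j^2$. The operators $e^{t\Delta}$ and the Fej\'er means are averages of the $\alpha_h$. Hence they are unital and completely positive, and they converge pointwise to the identity on $A$.

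The algebra $\cA$ consists of the elements with rapidly decreasing Fourier coefficients. It is closed under holomorphic functional calculus, and this calculus is continuous in the Fr\'echet topology. For invertible $x\in A$ put
\[
\Pi(x)=x(x^*x)^{-1/2}.
\]
Then $\Pi$ is a smooth retraction onto the unitary group. It preserves self-adjointness and maps the invertible elements of $\cA$ continuously into $\cA$.

\subsection{Sobolev spaces} The space $H^s$ has the norm $\|x\|_{H^s}^2=\sum_m\langle m\rangle^{2s}\|\hat x(m)\|_2^2$, so that $\cA=\bigcap_sH^s$. For a tuple $a=(a_1,\dots,a_d)$ we write $\|a\|_2^2=\sum_j\|a_j\|_2^2$. In particular, $\|x\|_{H^1}^2=\|x\|_2^2+\|\nabla x\|_2^2$.

The inclusion $H^s\subseteq H^r$ is compact for $s>r$. Since $d\le3$, the Cauchy--Schwarz inequality gives $H^2\subseteq A$ and
\begin{equation}\label{Eqn=Tail}
\|x-S_Rx\|\lesssim R^{-1/2}\|x\|_{H^2}.
\end{equation}
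If $x\in H^1\cap\cM$, then its Fej\'er means are bounded in $\cM$ and converge to $x$ in $H^1$, hence also $*$-strongly. It follows that $H^1\cap\cM$ is a $*$-algebra on which the Leibniz rule holds.

The usual product estimate is valid for all $\theta$.

\begin{lemma}\label{Lem=Product}
If $s_1,s_2\ge r\ge0$ and $s_1+s_2-r>d/2$, then $\|xy\|_{H^r}\lesssim\|x\|_{H^{s_1}}\|y\|_{H^{s_2}}$.
\end{lemma}
\begin{proof}
We have $\|\widehat{xy}(m)\|_2\lesssim\sum_k\|\hat x(k)\|_2\|\hat y(m-k)\|_2$. By the Cauchy--Schwarz inequality it suffices to bound
\[
\sum_k\langle m\rangle^{2r}\langle k\rangle^{-2s_1}\langle m-k\rangle^{-2s_2}
\]
uniformly in $m$. Each term is at most a constant times $\min(\langle k\rangle,\langle m-k\rangle)^{-2(s_1+s_2-r)}$, and these numbers have a uniformly bounded sum.
\end{proof}

In particular, $H^2$ is a Banach algebra for an equivalent norm, and $H^1$ and $L^2$ are Banach bimodules over it.

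\subsection{Energy and tension} Let $u\in H^1\cap\cM$ be unitary. The elements $a_j=u^*\partial_ju\in L^2$ are skew-adjoint. If $u$ is varied in the direction $u\zeta$, with $\zeta\in H^1\cap\cM$ skew-adjoint, then the derivative of the energy is
\begin{equation}\label{Eqn=Variation}
\sum_j\re\tau\big(\partial_ju^*\,\partial_j(u\zeta)\big)=\sum_j\re\tau(a_j^*\,\partial_j\zeta).
\end{equation}
For $u\in H^2$ this equals $-\re\tau\big((u^*\cT(u))^*\zeta\big)$.

For arbitrary $x\in H^2$ put
\[
\Gamma(x)=\sum_j\partial_jx^*\,\partial_jx,\qquad F(x)=x\,\Gamma(x).
\]
If $u\in H^2$ is unitary, then
\begin{equation}\label{Eqn=Tension}
\cT(u)=\Delta u+F(u)=\Delta u-\sum_j\partial_ju\;u^*\,\partial_ju .
\end{equation}
The last expression shows that $\cT(u^*)=\cT(u)^*$. The element $u^*\cT(u)=u^*\Delta u+\Gamma(u)$ is skew-adjoint, so it equals $\frac12(u^*\Delta u-(\Delta u^*)u)$. Hence a self-adjoint unitary is harmonic if and only if $[u,\Delta u]=0$.

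\subsection{Two quoted theorems} The first is due to Rieffel. Its first assertion follows from~\cite{Rie81}. The second follows from the description of the positive cone of $K_0(A_\theta)$ and from cancellation~\cite[Theorems 6.1 and 7.1]{Rie88}.

\begin{theorem}\label{Thm=Rieffel}
Suppose that $\theta$ has an irrational entry. Then $A$ contains nonzero projections of arbitrarily small trace. If $e,q\in A$ are projections with $\tau(e)<\tau(q)$, then $e$ is Murray--von Neumann equivalent to a subprojection of $q$.
\end{theorem}

The second is the \L ojasiewicz--Simon inequality. We state the Hilbert space case of~\cite[Theorem 2]{FM}.

\begin{theorem}\label{Thm=LS}
Let $X\subseteq Y$ be a continuous dense inclusion of real Hilbert spaces. Let $\cE\colon X\to\R$ and $\cG\colon X\to Y$ be real analytic, with $\cE'(x)h=\langle\cG(x),h\rangle_Y$ for all $x,h\in X$. Suppose that $\cG(0)=0$ and that $\cG'(0)\colon X\to Y$ is Fredholm of index zero. Then there are $C>0$ and $\gamma\in[\frac12,1)$ such that
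\[
|\cE(x)-\cE(0)|^\gamma\le C\|\cG(x)\|_Y
\]
for all $x$ in a neighbourhood of $0$ in $X$.
\end{theorem}

\section{A Bernstein inequality depending on the deformation parameter}\label{Sect=Bernstein}

This section contains all the arithmetic that we need. We first prove~\eqref{Eqn=IntroBernstein}, then determine when $\theta$ is subcritical, and finally derive Sobolev inequalities.

\begin{proposition}\label{Prop=Bernstein}
Let $\theta$ be arbitrary and $R\ge1$. If $x=S_Rx$, then
\[
\|x\|\lesssim\big(R^dN_\theta(R)\big)^{1/4}\|x\|_2 .
\]
In particular, $\|P_jx\|\lesssim\eta_j2^j\|P_jx\|_2$ for all $x\in L^2$ and $j\ge0$.
\end{proposition}
\begin{proof}
By passing to matrix entries and then to real and imaginary parts, we may assume that $n=1$ and $x=x^*$. Choose a state $\phi$ on $A_\theta$ with $|\phi(x)|=\|x\|$. Fix an even function $G\in C_c^\infty((-2,2)^d)$ with $G\ge0$ and $G=1$ on $[-1,1]^d$. In the minimal tensor product $A_\theta\otimes A_\theta$ put
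\[
W^m=U^m\otimes U^{-m},\qquad K=\sum_mG(m/R)\,W^m .
\]
Since $(\phi\otimes\phi)(W^m)=|\phi(U^m)|^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Eqn=StateBound}
\|x\|^2\le\|x\|_2^2\sum_{|m|_\infty\le R}|\phi(U^m)|^2\le\|x\|_2^2\,(\phi\otimes\phi)(K)\le\|x\|_2^2\,\|K\|.
\end{equation}

The element $K$ is self-adjoint, and $W^mW^k=e^{2\pi i\,m\cdot\theta k}W^{m+k}$. As $m\cdot\theta m=0$, we get
\[
K^2=\sum_{|k|_\infty\le4R}c_kW^k,\qquad
c_k=\sum_mG\Big(\frac mR\Big)G\Big(\frac{k-m}R\Big)e^{2\pi i\,m\cdot\theta k}.
\]
The functions $y\mapsto G(y)G(k/R-y)$ have a common compact support, and their derivatives of each order are uniformly bounded. Poisson summation therefore yields
\begin{equation}\label{Eqn=Poisson}
\|K\|^2\le\sum_k|c_k|\lesssim R^d\sum_{|k|_\infty\le4R}\ \sum_{l\in\Z^d}\big(1+R|\theta k-l|\big)^{-d-1}.
\end{equation}

Let $I,J\subseteq\R^d$ be half-open cubes with sides $R$ and $1/R$. We claim that at most $N_\theta(R)$ pairs $(k,l)\in\Z^d\times\Z^d$ satisfy $k\in I$ and $\theta k-l\in J$. Indeed, in such a pair $l$ is determined by $k$. If $(k_0,l_0)$ is a fixed one, then $k-k_0$ belongs to the set counted by $N_\theta(R)$.

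Now cover $[-4R,4R]^d$ by $9^d$ cubes $I$, and tile $\R^d$ by the cubes $J=R^{-1}(v+[0,1)^d)$, $v\in\Z^d$. By the claim, the double sum in~\eqref{Eqn=Poisson} is at most a constant times $N_\theta(R)\sum_v(1+|v|)^{-d-1}$. So $\|K\|^2\lesssim R^dN_\theta(R)$, and we conclude by~\eqref{Eqn=StateBound}.
\end{proof}

\begin{proposition}\label{Prop=Arithmetic}
\begin{enumerate}[\rm(1)]
\item A subcritical matrix has an irrational entry.
\item Let $d=2$. Then $(\eta_j)$ is bounded. It tends to zero if $\theta$ is irrational, and it is summable if in addition $\theta$ is not a Liouville number.
\item Let $d=3$. Then $(\eta_j)$ is summable for Lebesgue almost every $\theta$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) If $q\theta$ has integer entries, then every $k\in q\Z^d$ with $|k|_\infty\le R$ is counted. Thus $N_\theta(R)\gtrsim R^d$, and $\eta_j$ does not tend to zero.

(2) Let $\nu(R)$ be the number of integers $k$ with $|k|\le R$ and $\dist(k\theta,\Z)\le1/R$. Then $N_\theta(R)=\nu(R)^2$, so $\eta_j^2=2^{-j}\nu(2^j)\le3$. If $\theta$ is irrational, then $\nu(R)=o(R)$ by equidistribution. If it is not a Liouville number, then $\dist(k\theta,\Z)\ge c|k|^{-a}$ for all $k\ne0$, with some $c>0$ and $a\ge1$. Two distinct integers counted by $\nu(R)$ then differ by at least $(cR/2)^{1/a}$. Hence $\nu(R)\lesssim R^{1-1/a}$, and $\eta_j$ decays geometrically.

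(3) The number $N_\theta(R)$ depends only on the entries of $\theta$ modulo $1$. Let $\mathbb E$ denote the average over $(\theta_{12},\theta_{13},\theta_{23})\in[0,1]^3$. Let $R=2^j\ge4$ and $M=R/4$, and put
\[
f(y)=\prod_{r=1}^3\Big|\frac{2}{M}\sum_{s=0}^{M-1}e^{2\pi i s y_r}\Big|^2,\qquad y\in\R^3 .
\]
Then $f\ge0$, and $f(y)\ge1$ whenever $\dist_\infty(y,\Z^3)\le1/R$. The Fourier coefficients of $f$ are supported in $[-R,R]^3$ and are $O(R^{-3})$.

The average $\mathbb E\,e^{2\pi i\,l\cdot\theta k}$ equals $1$ if $k,l\in\Z^3$ are linearly dependent, and $0$ otherwise. A linearly dependent pair in $[-R,R]^3$ consists of two integer multiples of some $v\in\Z^3$ with $0<|v|_\infty\le R$. Consequently, with absolute constants,
\[
\mathbb E\,N_\theta(R)\le\sum_{|k|_\infty\le R}\mathbb E f(\theta k)\le CR^{-3}\sum_{0<|v|_\infty\le R}\Big(\frac{3R}{|v|_\infty}\Big)^2\le C'.
\]
Thus $\mathbb E\,\eta_j=O(2^{-j/4})$, and $\sum_j\eta_j$ is finite almost everywhere.
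\end{proof}

\begin{corollary}\label{Cor=Sobolev}
Let $\theta$ be subcritical.
\begin{enumerate}[\rm(1)]
\item For every $\eps>0$ there is $C_\eps$ such that
\[
\|x\|_4^2\le\eps\|x\|_2\|x\|_{H^1}+C_\eps\|x\|_2^2,\qquad x\in H^1.
\]
\item The quantity $\delta(t)=\sup_{0<s\le t}s^{1/2}\|e^{s\Delta}\colon L^2\to\cM\|$ tends to zero as $t\searrow0$.
\item If $\sum_j\eta_j<\infty$, then $H^1\subseteq A$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Let $x\ne0$, and put $a=\|x\|_2$ and $b=\|x\|_{H^1}$. By Proposition~\ref{Prop=Bernstein},
\[
\|P_jx\|_4\le\|P_jx\|^{1/2}\|P_jx\|_2^{1/2}\lesssim\eta_j^{1/2}2^{j/2}\min(a,2^{-j}b).
\]
Splitting the sum at $2^j=b/a$ gives $\sum_j2^{j/2}\min(a,2^{-j}b)\lesssim(ab)^{1/2}$. So for each $J$,
\[
\|x\|_4\le C_Ja+C\sup_{j>J}\eta_j^{1/2}\,(ab)^{1/2}.
\]
Take $J$ large and square.

(2) For $s\le1$, Proposition~\ref{Prop=Bernstein} gives
\[
s^{1/2}\|e^{s\Delta}x\|\lesssim\|x\|_2\sum_j\eta_j\,w_j(s),\qquad w_j(s)=2^js^{1/2}e^{-4^{j-1}s}.
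\]
The sums $\sum_jw_j(s)$ are uniformly bounded, each $w_j(s)$ tends to zero with $s$, and $\eta_j\to0$. The claim follows.

(3) We have $\sum_j\|P_jx\|\lesssim\|x\|_{H^1}\sum_j\eta_j$.
\end{proof}

\begin{remark}
It is stated in~\cite[Section 3]{Ros} that $H^1$ is not contained in $A_\theta$ for $d=2$. By Corollary~\ref{Cor=Sobolev}(3), this is not correct when $\theta$ is irrational and not a Liouville number. The argument in~\cite{Ros} compares Fourier coefficients with the commutative case. It shows that elements of $H^1$ need not have absolutely convergent Fourier series, but it does not apply to the operator norm, which depends on $\theta$.
\end{remark}

\section{Short time existence and a priori estimates}\label{Sect=Estimates}

In this section we show that the flow exists as long as it is bounded in $H^2$, and then we establish such a bound. Only the second step depends on $\theta$. In view of~\eqref{Eqn=Tension}, we consider the integral equation
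\begin{equation}\label{Eqn=Duhamel}
u(t)=e^{t\Delta}u_0+\int_0^te^{(t-r)\Delta}F(u(r))\,dr .
\end{equation}

\begin{proposition}\label{Prop=Local}
Let $\theta$ be arbitrary and let $u_0\in H^2$.
\begin{enumerate}[\rm(1)]
\item Equation~\eqref{Eqn=Duhamel} has a unique maximal solution $u\in C([0,t_*);H^2)$. If $t_*<\infty$, then $u$ is unbounded in $H^2$. The map $(t,u_0)\mapsto u(t)$ is continuous for the $H^2$-norm wherever it is defined.
\item If $\|u\|_{H^2}\le M$ on $[t-1,t]$, then $\|u(t)\|_{H^s}\le C_{M,s}$ for every $s$.
\item If $u_0\in\cA$ is unitary, then $u$ is a smooth path of unitaries in $\cA$ and solves~\eqref{Eqn=Flow}. If $u_0$ is also self-adjoint, then so is every $u(t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $s\ge2$. By Lemma~\ref{Lem=Product}, multiplication is bounded from $H^s\times H^{s-1}$ to $H^{s-1}$, and from $H^{s-1}\times H^{s-1}$ to $H^{s-7/4}$. Hence
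\begin{equation}\label{Eqn=Cubic}
F\colon H^s\to H^{s-7/4}\quad\text{is a bounded real cubic map.}
\end{equation}
Moreover, $\|e^{t\Delta}\colon H^r\to H^{r+\sigma}\|\lesssim1+t^{-\sigma/2}$ for $\sigma\ge0$.

(1) The function $t^{-7/8}$ is integrable at zero. So if $\|u_0\|_{H^2}\le M$, the right-hand side of~\eqref{Eqn=Duhamel} is a contraction of the ball of radius $2M$ in $C([0,t_M];H^2)$, where $t_M>0$ depends only on $M$. The fixed point is a Lipschitz function of $u_0$. All assertions follow by continuation.

(2) We apply~\eqref{Eqn=Duhamel} with initial time $t_0$. For $t'-t_0$ in a bounded range this gives
\begin{equation}\label{Eqn=Bootstrap}
\|u(t')\|_{H^{s+1/8}}\le\|e^{(t'-t_0)\Delta}u(t_0)\|_{H^{s+1/8}}+C\sup_{[t_0,t']}\|u\|_{H^s}^3,
\end{equation}
since $t^{-15/16}$ is integrable at zero. The first term on the right is at most a constant times $(t'-t_0)^{-1/16}\|u(t_0)\|_{H^s}$. By induction on $k$, the norm of $u$ in $H^{2+k/8}$ is at most $C_{M,k}$ on $[t-2^{-k},t]$.

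(3) By~\eqref{Eqn=Bootstrap} with $t_0=0$, the solution is bounded in every $H^s$ on compact subintervals of $[0,t_*)$. By interpolation it is continuous with values in $\cA$. It then satisfies $\partial_tu=\Delta u+F(u)$, so it is smooth in time.

Put $w=u^*u-1$ and $\Gamma=\Gamma(u)$. Then
\[
(\partial_t-\Delta)w=\Gamma u^*u+u^*u\,\Gamma-2\Gamma=\Gamma w+w\Gamma .
\]
Hence $\frac{d}{dt}\|w\|_2^2\le4\|\Gamma\|\|w\|_2^2$, and $w=0$ by Gronwall's lemma. As $\tau$ is a faithful trace, $u$ is unitary. It solves~\eqref{Eqn=Flow} by~\eqref{Eqn=Tension}. The path $u^*$ also solves the flow equation, because $\cT(u^*)=\cT(u)^*$. The last assertion thus follows from uniqueness.
\end{proof}

The next lemma is the step that fails on commutative tori.

\begin{lemma}\label{Lem=Coercive}
Let $\theta$ be subcritical. Every unitary $u\in\cA$ with $E(u)\le\Lambda$ satisfies
\[
\|u\|_{H^2}\le2\|\cT(u)\|_2+C_\Lambda .
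\]
\end{lemma}
\begin{proof}
By~\eqref{Eqn=Tension} and Corollary~\ref{Cor=Sobolev}(1),
\[
\begin{split}
\|u\|_{H^2}=\|u-\Delta u\|_2&\le1+\|\cT(u)\|_2+\sum_j\|\partial_ju\|_4^2\\
&\le1+\|\cT(u)\|_2+\eps d(2\Lambda)^{1/2}\|u\|_{H^2}+2C_\eps\Lambda .
\end{split}
\]
Choose $\eps$ with $\eps d(2\Lambda)^{1/2}\le\frac12$.
\end{proof}

\begin{proposition}\label{Prop=Global}
Let $\theta$ be subcritical and let $u_0\in\cA$ be a unitary with $E(u_0)\le\Lambda$. Then $t_*=\infty$, and
\[
\|u(t)\|_{H^s}\le C_{\Lambda,s}\qquad\text{for all }t\ge2\text{ and all }s.
\]
\end{proposition}
\begin{proof}
Put $a_j=u^*\partial_ju$, $\xi=u^*\partial_tu=\sum_j\partial_ja_j$ and $y=\|\xi\|_2^2=\|\cT(u)\|_2^2$. By~\eqref{Eqn=Variation},
\begin{equation}\label{Eqn=Dissipation}
\frac d{dt}E(u)=-y,\qquad\text{so that}\qquad E(u(t))\le\Lambda,\quad\int_0^{t_*}y\,dt\le\Lambda .
\end{equation}
Differentiating $a_j$ gives $\partial_ta_j=\partial_j\xi+[a_j,\xi]$. Apply $\partial_j$ and sum over $j$. Since $\sum_j[\partial_ja_j,\xi]=[\xi,\xi]=0$, we obtain
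\[
\partial_t\xi=\Delta\xi+\sum_j[a_j,\partial_j\xi].
\]
Pairing with $\xi$ and using H\"older's inequality,
\[
\tfrac12y'+\|\xi\|_{H^1}^2\le y+2\sum_j\|a_j\|_4\|\xi\|_4\|\xi\|_{H^1}.
\]
Corollary~\ref{Cor=Sobolev}(1) and Lemma~\ref{Lem=Coercive} give
\[
\|\xi\|_4\lesssim y^{1/4}\|\xi\|_{H^1}^{1/2},\qquad
\|a_j\|_4\lesssim\|\partial_ju\|_2^{1/2}\|u\|_{H^2}^{1/2}\le C_\Lambda(1+y)^{1/4}.
\]
By Young's inequality, the last sum is therefore at most $\|\xi\|_{H^1}^2+C_\Lambda(1+y)y$. Hence $y'\le C_\Lambda(1+y)y$. Integrating the derivative of $\log(1+y)$ and using~\eqref{Eqn=Dissipation}, we find
\begin{equation}\label{Eqn=Gronwall}
1+y(t)\le e^{C_\Lambda\Lambda}\big(1+y(t_0)\big),\qquad 0\le t_0\le t<t_* .
\end{equation}

Take $t_0=0$. By Lemma~\ref{Lem=Coercive} the solution is bounded in $H^2$, so $t_*=\infty$. Next, by~\eqref{Eqn=Dissipation} there is $t_0\in[0,1]$ with $y(t_0)\le\Lambda$. With this choice,~\eqref{Eqn=Gronwall} and Lemma~\ref{Lem=Coercive} bound $\|u(t)\|_{H^2}$ for $t\ge1$ in terms of $\Lambda$ alone. Proposition~\ref{Prop=Local}(2) gives the remaining bounds.
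\end{proof}

\section{Proof of Theorem A and sharpness}\label{Sect=ProofA}

\subsection{Convergence} We begin by checking the hypotheses of Theorem~\ref{Thm=LS} in an exponential chart.

\begin{lemma}\label{Lem=Loj}
Let $v\in\cA$ be a harmonic unitary. There are $\sigma,C_v>0$ and $\gamma\in[\frac12,1)$ such that
\[
|E(u)-E(v)|^\gamma\le C_v\|\cT(u)\|_2
\]
for every unitary $u\in\cA$ with $\|u-v\|_{H^2}<\sigma$.
\end{lemma}
\begin{proof}
Let $X$ and $Y$ be the real Hilbert spaces of skew-adjoint elements in $H^2$ and $L^2$. For $x\in X$ put $\cE(x)=E(ve^x)$. The derivative of $e^x$ in the direction $h$ is $e^xJ_xh$, where
\[
J_xh=\int_0^1e^{-rx}he^{rx}\,dr .
\]
The operator $J_x$ is a contraction of $Y$ with adjoint $J_{-x}$. By~\eqref{Eqn=Variation} we have $\cE'(x)h=\langle\cG(x),h\rangle_Y$, where
\[
\cG(x)=-J_{-x}\sum_j\partial_j\big(e^{-x}v^*\,\partial_j(ve^x)\big).
\]
In particular, $\|\cG(x)\|_2\le\|\cT(ve^x)\|_2$ and $\cG(0)=0$. The maps $\cE$ and $\cG$ are real analytic, because $H^2$ is a Banach algebra and $H^1$, $L^2$ are bimodules over it. As $v$ is harmonic,
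\[
\cG'(0)h=-\Delta h-\sum_j\partial_j[v^*\partial_jv,h].
\]
This differs from the isomorphism $1-\Delta\colon X\to Y$ by an operator that is bounded from $H^1$ to $L^2$, and hence compact on $X$. So Theorem~\ref{Thm=LS} applies.

Finally, if $u$ is close to $v$ in $H^2$, then the power series for $x=\log(v^*u)$ converges in $H^2$. Its sum is small and skew-adjoint, and $u=ve^x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm=A}]
Every smooth unitary solution of~\eqref{Eqn=Flow} satisfies~\eqref{Eqn=Duhamel}. So all assertions except convergence follow from Propositions~\ref{Prop=Local} and~\ref{Prop=Global}.

The trajectory is bounded in every $H^s$, hence relatively compact in $\cA$. By~\eqref{Eqn=Dissipation} there are times $t_k\to\infty$ such that $\|\cT(u(t_k))\|_2\to0$ and $u(t_k)\to v$ in $\cA$. Then $v$ is harmonic, and $g(t)=E(u(t))-E(v)$ decreases to zero. If $g$ vanishes at some time, then $u$ is constant from that time on and we are done. So assume that $g>0$.

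Take $\sigma$, $C_v$ and $\gamma$ from Lemma~\ref{Lem=Loj}. Since $\|x\|_{H^2}^2\le\|x\|_2\|x\|_{H^4}$, there is $\rho>0$ such that $\|u(t)-v\|_2\le\rho$ implies $\|u(t)-v\|_{H^2}<\sigma$. At all such times,
\begin{equation}\label{Eqn=Length}
-\frac d{dt}\,g^{1-\gamma}=(1-\gamma)g^{-\gamma}\|\cT(u)\|_2^2\ge\frac{1-\gamma}{C_v}\|\partial_tu\|_2 .
\end{equation}
Choose $k$ with $\|u(t_k)-v\|_2+\frac{C_v}{1-\gamma}g(t_k)^{1-\gamma}<\rho$. Integrating~\eqref{Eqn=Length} from $t_k$ shows that $\|u(t)-v\|_2$ cannot reach $\rho$ at a later time, and that the trajectory has finite length in $L^2$. Thus $u(t)\to v$ in $L^2$. By interpolation it converges in every $H^s$.
\end{proof}

\subsection{Rational parameters} For $d=n=2$, the following is a converse to Theorem~\ref{Thm=A}.

\begin{proposition}\label{Prop=Sharp}
Let $d=n=2$ and let $\theta$ be rational. There is a self-adjoint unitary $u_0\in\cA$ for which~\eqref{Eqn=Flow} has no global solution converging in $\cA$ to a harmonic unitary.
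\end{proposition}
\begin{proof}
Let $q\ge1$ be an integer with $q\theta\in\Z$. The unitaries $U^{(q,0)}$ and $U^{(0,q)}$ commute and generate a copy of $C(\T^2)$, on which $\partial_1,\partial_2$ act as $q$ times the partial derivatives. The traceless self-adjoint unitaries in $M_2$ form a round sphere $S^2$. Let $u_0\in M_2(C^\infty(\T^2))$ be a map $\T^2\to S^2$ of degree one.

The iteration that solves~\eqref{Eqn=Duhamel} preserves Fourier support in $q\Z^2$. By Proposition~\ref{Prop=Local}, the solution is therefore a continuous family of smooth maps $\T^2\to S^2$. A harmonic limit would be a harmonic map $\T^2\to S^2$ of degree one in the classical sense. No such map exists~\cite{EW}.
\end{proof}

\section{Regularity, multiplicity and proof of Theorem B}\label{Sect=ProofB}

\subsection{Weak solutions} Call $a\in(L^2)^d$ \emph{divergence free} if $\sum_j\partial_ja_j=0$. For such $a$ and for $x,y\in H^1\cap\cM$ put
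\begin{equation}\label{Eqn=Q}
Q(x,y,a)=\sum_j\tau(x\,\partial_jy\,a_j)=-\sum_j\tau(\partial_jx\,y\,a_j).
\end{equation}
The two expressions agree because $xy\in H^1$. We need the following version of the inequalities of Wente~\cite{Wen} and of Coifman, Lions, Meyer and Semmes~\cite{CLMS}.

\begin{lemma}\label{Lem=Wente}
If $(\eta_j)$ is bounded, then $|Q(x,y,a)|\lesssim\|x\|_{H^1}\|y\|_{H^1}\|a\|_2$.
\end{lemma}
\begin{proof}
By taking Fej\'er means, we may assume that all entries are trigonometric polynomials. Expand $Q$ into the terms $Q(P_ix,P_ky,P_la)$. Such a term vanishes unless the two largest of the indices $i,k,l$ differ by at most one.

In each remaining term, estimate the factor with the smallest index in operator norm by Proposition~\ref{Prop=Bernstein}, and the other two factors in $L^2$. Use the second expression in~\eqref{Eqn=Q} if $i$ is smallest, and the first one otherwise. In all cases the undifferentiated one of $x,y$ carries one of the two largest indices. We get
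\[
|Q(P_ix,P_ky,P_la)|\lesssim2^{\min(i,k,l)-\max(i,k,l)}\|P_ix\|_{H^1}\|P_ky\|_{H^1}\|P_la\|_2 .
\]
Sum the geometric series over the smallest index, and apply the Cauchy--Schwarz inequality to the other two.
\end{proof}

\begin{proposition}\label{Prop=Regularity}
If $(\eta_j)$ is bounded, then every weakly harmonic unitary is smooth. In particular this holds for $d=2$ and all $\theta$.
\end{proposition}
\begin{proof}
Let $u$ be weakly harmonic, so that $a=(u^*\partial_ju)_j$ is divergence free. Since $\partial_ju=ua_j$, we have
\[
\sum_j\tau(\partial_jx\,\partial_ju)=-Q(x,u,a),\qquad x\in H^1\cap\cM .
\]
The same identity holds for $u'=\alpha_h(u)$ and $a'=\alpha_h(a)$. Put $z=u'-u$ and $c=a'-a$. Subtracting the two identities for $x=z^*$ gives
\begin{equation}\label{Eqn=Difference}
\|\nabla z\|_2^2=-Q(z^*,z,a')-Q(z^*,u,c).
\end{equation}
Next, $c_j=z^*\partial_ju'+u^*\partial_jz$, and $c^*$ is divergence free. Hence
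\[
\|c\|_2^2=Q(z^*,u',c^*)+Q(u^*,z,c^*),
\]
and Lemma~\ref{Lem=Wente} gives $\|c\|_2\le C_u\|z\|_{H^1}$.

Given $\eps>0$, choose $R$ with $\|u-S_Ru\|_{H^1}+\|a-S_Ra\|_2\le\eps$. Then also $\|a'-S_Ra'\|_2\le\eps$, for every $h$. In~\eqref{Eqn=Difference}, split $a'$ and $u$ into their partial sums and their tails. Apply Lemma~\ref{Lem=Wente} to the tails, and estimate $S_Ra_j'$ and $\partial_jS_Ru$ in operator norm. This yields
\[
\|\nabla z\|_2^2\le C_u\,\eps\,\|z\|_{H^1}^2+C_{u,\eps}\|z\|_2\|z\|_{H^1},
\]
with constants independent of $h$. Fixing a small $\eps$, we obtain
\[
\|\alpha_h(u)-u\|_{H^1}\le C_u\|\alpha_h(u)-u\|_2\le C_u|h|\,\|\nabla u\|_2 .
\]
Dividing by $|h|$ and applying Fatou's lemma to the Fourier coefficients shows that $u\in H^2$. The equation now reads $\Delta u=-F(u)$. By~\eqref{Eqn=Cubic}, $u\in H^s$ implies $u\in H^{s+1/4}$ for every $s\ge2$. So $u\in\cA$.
\end{proof}

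\subsection{Cohomology of the components} Let $\theta$ be subcritical and let $\cC$ be as in Theorem~\ref{Thm=B}(3). We speak of the \emph{unitary case} and the \emph{self-adjoint case}. For a smooth map $f$ from a finite dimensional manifold $Z$ to the unitaries of $A$, respectively to its self-adjoint unitaries, consider the Chern character forms
\[
\omega_k(f)=\tau\big((f^{-1}df)^k\big)\quad(k\text{ odd}),\qquad\text{respectively}\qquad
\omega_k(f)=\tau\big(f\,(df)^k\big)\quad(k\text{ even}).
\]
They are closed. In the first case $d\omega_k=-\tau((f^{-1}df)^{k+1})$ vanishes by graded cyclicity. In the second case $d\omega_k=\tau((df)^{k+1})$ vanishes because $f^2=1$ and $f$ anticommutes with $df$.

Let $Z$ be compact. Two smooth maps $f,g$ as above at uniform distance less than $1$ are joined by the smooth homotopy $\Pi((1-s)f+sg)$. For a continuous map $f\colon Z\to\cC$, we may therefore define $[\omega_k(f)]\in H^k(Z;\C)$ by means of any such smooth map at distance less than $\frac12$ from $f$. One exists by a partition of unity argument followed by $\Pi$. The class is locally constant in $f$, so it is a homotopy invariant.

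\begin{lemma}\label{Lem=Cycles}
There are arbitrarily large $k$ for which one can find a compact manifold $Z$ and a map $f\colon Z\to\cC\cap\cA$, continuous for the topology of $\cA$, with $[\omega_k(f)]\neq0$.
\end{lemma}
\begin{proof}
In the self-adjoint case choose a projection $p$ with $1-2p\in\cC$. In the unitary case choose any projection $p\ne0,1$ in $A$. Let $N\ge1$. By Proposition~\ref{Prop=Arithmetic}(1) and Theorem~\ref{Thm=Rieffel}, there is a nonzero projection $e$ with $\tau(e)<\tau(p)$ and $N\tau(e)<\tau(1-p)$. Applying the same theorem repeatedly, we find mutually orthogonal projections $e_0\le p$ and $e_1,\dots,e_N\le1-p$, all equivalent to $e$. They are the images of the diagonal matrix units under a $*$-homomorphism $\iota\colon M_{N+1}\to A$, and $\tau\circ\iota=\tau(e)\Tr$.

In the unitary case take $v\in\cC$, $Z=U(N+1)$ and $f(g)=v(\iota(g)+1-\iota(1))$. Then
\[
\omega_{2N+1}(f)=\tau(e)\Tr\big((g^{-1}dg)^{2N+1}\big).
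\]
This is a nonzero multiple of one of the standard generators of $H^*(U(N+1);\C)$.

In the self-adjoint case let $Z=\C P^N$ be the set of rank one projections $q\in M_{N+1}$, and put $f(q)=1-2(p-e_0+\iota(q))$. Since $\Tr((dq)^{2N})=0$, we have
\[
\omega_{2N}(f)=-2\cdot4^N\tau(e)\Tr\big(q\,(dq)^{2N}\big).
\]
This represents a nonzero multiple of the $N$-th power of the first Chern class of the tautological bundle, which is nonzero.

In both cases $Z$ is connected and $f(Z)$ meets $\cC$, so $f(Z)\subseteq\cC$. Finally, replace $f$ by the uniformly close map $\Pi\circ e^{s\Delta}\circ f$ with $s>0$ small.
\end{proof}

\subsection{Conclusion} The last step is a deformation argument of Lusternik--Schnirelmann type; compare~\cite{Pal}.

\begin{proof}[Proof of Theorem~\ref{Thm=B}]
Part (1) is contained in Proposition~\ref{Prop=Regularity}.

(2) Harmonic unitaries are stationary solutions of~\eqref{Eqn=Flow}. By Proposition~\ref{Prop=Global}, those of energy at most $\Lambda$ are bounded in every $H^s$. They form a closed set, which is therefore compact in $\cA$. By Lemma~\ref{Lem=Loj}, the energy is locally constant on this set.

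(3) The set $\cC\cap\cA$ is not empty, by Lemma~\ref{Lem=Cycles}. By Theorem~\ref{Thm=A}, each of its elements flows to a harmonic element of $\cC$ of no larger energy. By (2), there is a least energy among the harmonic elements of $\cC$. This is the minimum of $E$ on $\cC\cap\cA$.

Suppose now that all harmonic elements of $\cC$ have energy less than $\Lambda$. Denote the flow by $\Phi_t$, and put
\[
\cK=\{\Phi_2(u):u\in\cC\cap\cA,\ E(u)\le\Lambda\}.
\]
By Proposition~\ref{Prop=Global} and~\eqref{Eqn=Tail}, there is $R$ with $\|u-S_Ru\|<\frac1{10}$ for all $u\in\cK$. Let $V$ be the range of $S_R$ in the unitary case, and its self-adjoint part in the self-adjoint case. Let $D$ be the real dimension of $V$, and let $O\subseteq V$ be the open set of elements that are invertible in $A$.

We claim that $[\omega_k(g)]=0$ whenever $k>D$ and $g\colon Z\to\cK$ is a continuous map on a compact manifold. Approximating $S_R\circ g$, we find a smooth map $h\colon Z\to V$ at distance less than $\frac1{10}$ from $g$. It takes values in $O$, and $\Pi\circ h$ is at distance at most $\frac15$ from $g$. The form $\omega_k(\Pi\circ h)$ is the pull-back of a $k$-form on the $D$-dimensional manifold $O$, so it is zero. This proves the claim.

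Choose $k>D$ and $f\colon Z\to\cC\cap\cA$ as in Lemma~\ref{Lem=Cycles}. The sets $\{z\in Z:E(\Phi_t(f(z)))<\Lambda\}$ are open by Proposition~\ref{Prop=Local}(1), and they increase with $t$. They cover $Z$, because every trajectory converges to a harmonic element of $\cC$. Hence one of them is all of $Z$. For this $t$, the map $\Phi_{t+2}\circ f$ takes values in $\cK$ and is homotopic to $f$. The claim gives $[\omega_k(f)]=0$, a contradiction.
\end{proof}

\begin{remark}
For $d=2$, harmonic unitaries of large energy can also be written down as $U^m(1-2p)$, where $p$ is a self-dual projection of large charge. Theorem~\ref{Thm=B}(3) is of interest mainly for projections, where the charge is fixed on each component, and for $d=3$.
\end{remark}

\section{Arbitrary targets and proof of Theorem C}\label{Sect=Targets}

In this section $\theta$ is subcritical. We define the $K$-theory class of a finite energy map by mollification, in the spirit of the degree theory of Brezis and Nirenberg~\cite{BN}. The point is that one mollification scale works for all maps of bounded energy.

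\begin{lemma}\label{Lem=Multiplicative}
Let $\delta$ be as in Corollary~\ref{Cor=Sobolev}(2). For $x,y\in H^1$ and $t>0$,
\[
\|e^{t\Delta}(xy)-e^{t\Delta}(x)\,e^{t\Delta}(y)\|\le6\,\delta(t)^2\,\|\nabla x\|_2\|\nabla y\|_2 .
\]
\end{lemma}
\begin{proof}
By duality and the semigroup law, $\|e^{s\Delta}\colon L^1\to\cM\|\le2\delta(t)^2/s$ for $0<s\le t$. By continuity we may thus assume that $x,y$ are trigonometric polynomials. Differentiating $e^{(t-s)\Delta}(e^{s\Delta}x\cdot e^{s\Delta}y)$ in $s$, we get
\[
e^{t\Delta}(xy)-e^{t\Delta}(x)\,e^{t\Delta}(y)=2\int_0^te^{(t-s)\Delta}\Big(\sum_je^{s\Delta}\partial_jx\cdot e^{s\Delta}\partial_jy\Big)\,ds .
\]
For $s\le t/2$ we estimate the inner sum in $L^1$. The integrand then has norm at most $4\delta(t)^2t^{-1}\|\nabla x\|_2\|\nabla y\|_2$. For $s\ge t/2$ we estimate both factors in operator norm, which gives the same bound with $2$ in place of $4$.
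\end{proof}

Let $\varphi$ be a finite energy map and put $\varphi_t=e^{t\Delta}\circ\varphi$. These are unital completely positive maps from $B$ to $A$, and $t\mapsto\varphi_t(b)$ is norm continuous on $(0,\infty)$. For all $b,b'\in B$ and $\Lambda>0$ we have
\begin{equation}\label{Eqn=Uniform}
\lim_{t\searrow0}\ \sup_{E(\varphi)\le\Lambda}\|\varphi_t(bb')-\varphi_t(b)\varphi_t(b')\|=0 .
\end{equation}
Indeed, if $b$ is a polynomial in the generators and their adjoints, then $\|\nabla\varphi(b)\|_2\le C_{b,\Lambda}$ by the Leibniz rule. For such elements~\eqref{Eqn=Uniform} follows from Lemma~\ref{Lem=Multiplicative}. The general case follows by density, since the $\varphi_t$ are contractions.

Thus $(\varphi_t)$ is an asymptotic morphism in the sense of Connes and Higson~\cite{CH}, and we let $K_*(\varphi)$ be the map that it induces. Explicitly, for a projection $e$ and a unitary $w$ in matrix algebras over $B$,
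\begin{equation}\label{Eqn=KMap}
K_0(\varphi)[e]=\big[1_{(1/2,\infty)}(\varphi_t(e))\big],\qquad K_1(\varphi)[w]=[\varphi_t(w)].
\end{equation}
Here $t>0$ is any number such that $\varphi_s(e)-\frac12$, respectively $\varphi_s(w)$, is invertible for all $s\in(0,t]$. If $\varphi(B)\subseteq A$, then $\varphi_t\to\varphi$ pointwise in norm, and we recover the usual map.

\begin{lemma}\label{Lem=Closed}
Let $\varphi^{(k)}$ be finite energy maps with $E(\varphi^{(k)})\le\Lambda$, and suppose that $\varphi^{(k)}(b_i)$ converges in $L^2$ for each $i$. Then $\varphi^{(k)}$ converges pointwise in $L^2$ to a finite energy map $\varphi$ with $E(\varphi)\le\liminf_kE(\varphi^{(k)})$. For each $\kappa\in K_*(B)$ we have $K_*(\varphi^{(k)})\kappa=K_*(\varphi)\kappa$ for all large $k$.
\end{lemma}
\begin{proof}
Closed balls of $\cM$ are complete in the $L^2$-norm, and multiplication is $L^2$-continuous on them. So $\varphi^{(k)}(b)$ converges in $L^2$ when $b$ is a polynomial in the generators and their adjoints, and then by density for all $b\in B$. The limit $\varphi$ is a unital $*$-homomorphism into $\cM$. The bound on its energy is Fatou's lemma for the Fourier coefficients.

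Let $e$ be a projection over $B$. By~\eqref{Eqn=Uniform}, there is $t>0$ such that
\[
\|\psi_s(e)^2-\psi_s(e)\|\le\tfrac18
\]
for all $s\le t$ and all finite energy maps $\psi$ with $E(\psi)\le\Lambda$. This one value of $t$ may therefore be used in~\eqref{Eqn=KMap} for $\varphi$ and for all $\varphi^{(k)}$. Since $e^{t\Delta}\colon L^2\to A$ is bounded, $\varphi^{(k)}_t(e)\to\varphi_t(e)$ in norm. The spectral projections in~\eqref{Eqn=KMap} then converge in norm, so their classes eventually agree.

For a unitary $w$ we argue in the same way, choosing $t$ such that $\psi_s(w)^*\psi_s(w)$ and $\psi_s(w)\psi_s(w)^*$ are within $\frac12$ of the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm=C}]
Take a minimising sequence $\varphi^{(k)}$ with $K_*(\varphi^{(k)})=K_*(\varphi_0)$. The elements $\varphi^{(k)}(b_i)$ are bounded in $H^1$, so along a subsequence they converge in $L^2$. By Lemma~\ref{Lem=Closed}, the limit $\varphi$ satisfies $K_*(\varphi)=K_*(\varphi_0)$ and is a minimiser. The last assertion follows from Corollary~\ref{Cor=Sobolev}(3), applied to the images of the generators.
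\end{proof}

\begin{corollary}
Let $B=C(\T)$ with the coordinate function as generator, or $B=\C^2$ with generator $(1,-1)$. Then every minimiser in Theorem~\ref{Thm=C} sends the generator to a smooth harmonic unitary.
\end{corollary}
\begin{proof}
Let $u$ be the image of the generator, put $a_j=u^*\partial_ju$, and let $h\in\cA$ be skew-adjoint. Consider the path $ue^{sh}$ in the first case and $e^{-sh}ue^{sh}$ in the second. By Lemma~\ref{Lem=Closed}, the $K$-theory class is constant along it. So the derivative of the energy at $s=0$ vanishes.

In the first case this derivative is $\sum_j\re\tau(a_j^*\partial_jh)$, by~\eqref{Eqn=Variation}. In the second case it is
\[
\sum_j\re\tau\big(\partial_ju\,\partial_j[u,h]\big)=\sum_j\re\tau\big([\partial_ju,u]\,\partial_jh\big)=2\sum_j\re\tau(a_j^*\partial_jh).
\]
As the $a_j$ are skew-adjoint, $u$ is weakly harmonic. Now apply Proposition~\ref{Prop=Regularity}.
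\end{proof}

\begin{remark}\label{Rmk=Limits}
When $B$ is a noncommutative $2$-torus with its two canonical generators, \eqref{Eqn=Energy} is a constant multiple of the action of Mathai and Rosenberg. Theorem~\ref{Thm=C} then gives a minimiser in the $K$-theory class of every smooth unital homomorphism. We do not know whether these minimisers are smooth. In particular, we do not answer the question in~\cite[Section 3.1]{MR} of whether a smooth proper endomorphism of $A_\theta$ can minimise the energy. We also do not know whether subcriticality is necessary in Theorem~\ref{Thm=A} when $d=3$.
\end{remark}

\end{document}
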